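# The extension complexity of the correlation polytope is $2^n$ up to a polynomial factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** The extension complexity of the correlation polytope, and equivalently of the cut polytope, has been known to lie between $1.5^n$ and $2^n$. We show that it is $2^n/n^{O(1)}$. More generally, for every $X\subseteq\{0,1\}^n$, every linear extended formulation of $\operatorname{conv}\{xx^{\mathsf T}:x\in X\}$ has at least $|X|/n^{O(1)}$ inequalities. The same method shows that every semidefinite extended formulation has size at least $|X|^{1/7}/n^{O(1)}$. Both proofs split the cube into the classes of a linear checksum, a device resembling one that Sergeev recently used to prove upper bounds for unique disjointness.

## 1. Introduction

The *extension complexity* $\operatorname{xc}(P)$ of a polytope $P$ is the least number of inequalities describing a polyhedron that maps affinely onto $P$. The *semidefinite extension complexity* $\operatorname{xc}_{\rm psd}(P)$ is the least $r$ such that $P$ is an affine image of an affine slice of the cone of real $r\times r$ positive semidefinite (psd) matrices.

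For $X\subseteq\{0,1\}^n$ with $|X|\ge2$, put
$$\operatorname{COR}(X)=\operatorname{conv}\{xx^{\mathsf T}:x\in X\}.$$
Linear optimization over this polytope is quadratic optimization over $X$. Using one nonnegative variable for each vertex gives
$$\operatorname{xc}_{\rm psd}(\operatorname{COR}(X))\le\operatorname{xc}(\operatorname{COR}(X))\le|X|.$$
For $X=\{0,1\}^n$ we obtain the *correlation polytope* $\operatorname{COR}(n)$, which is affinely isomorphic to the cut polytope of $K_{n+1}$ [6].

### Previous results

**Linear formulations.** Fiorini, Massar, Pokutta, Tiwary and de Wolf [7] proved $\operatorname{xc}(\operatorname{COR}(n))\ge2^{\Omega(n)}$. Braun and Pokutta [4] obtained $1.24^n$. Kaibel and Weltge [11] obtained $1.5^n$, which is the best previous bound I know of.

All three proofs use the unique disjointness matrix. Sergeev [16] showed that this partial matrix has covering rank $n^{O(1)}1.5^n$ and partition rank $O(1.89^n)$. Hence no argument using only its specified entries can show that the base $2$ is optimal.

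For the quadratic assignment polytope, where $X$ is the set of $k\times k$ permutation matrices, the best bounds I know of are $2^{\Omega(k)}$ from below (see Aurora and Tiwary [1]) and $k!$ from above.

**Semidefinite formulations.** Lee, Raghavendra and Steurer [12] proved $\operatorname{xc}_{\rm psd}(\operatorname{COR}(n))\ge2^{\Omega(n^{2/13})}$. A very recent preprint [18] announces exponential lower bounds for semidefinite relaxations of constraint satisfaction problems. I have not seen its full text. It may imply a bound $2^{\Omega(n)}$ for $\operatorname{COR}(n)$, and I claim no priority for that qualitative statement.

### New results

For a symmetric $n\times n$ matrix $Y$, write
$$\widehat Y=\begin{pmatrix}Y&-\operatorname{diag}Y\\-(\operatorname{diag}Y)^{\mathsf T}&1\end{pmatrix}.$$
The condition $\widehat Y\succeq0$ defines the standard semidefinite relaxation of $\operatorname{COR}(n)$. In cut coordinates it is the Goemans–Williamson relaxation.

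**Theorem 1.** *For every $X\subseteq\{0,1\}^n$ with $|X|\ge2$,*
$$\frac{|X|}{(6n)^{102}}\le\operatorname{xc}(\operatorname{COR}(X))\le|X|.$$
*The lower bound also holds for $\operatorname{xc}(P)$ whenever $P$ is a polytope with*
$$\operatorname{COR}(X)\subseteq P\subseteq\{Y:\widehat Y\succeq-(6n)^{-27}\,\mathrm{Id}\}.\tag{1}$$

**Theorem 2.** *For every $X\subseteq\{0,1\}^n$ with $|X|\ge2$,*
$$\operatorname{xc}_{\rm psd}(\operatorname{COR}(X))\ge\frac{|X|^{1/7}}{(4n)^6}.$$

Theorem 1 determines the extension complexity of every polytope $\operatorname{COR}(X)$ up to a polynomial factor. Here are some instances.

| $X$ | Polytope | Extension complexity |
|---|---|---|
| $\{0,1\}^n$ | correlation, cut | $2^n/n^{O(1)}$ |
| $k\times k$ permutation matrices | quadratic assignment | $k!/k^{O(1)}$ |
| spanning trees of $K_k$ | quadratic spanning tree | $k^{k-O(1)}$ |
| indicator encodings of $[q]^k$ | pairwise marginal | $q^k/(qk)^{O(1)}$ |
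| vectors of weight $k$ | $k$-clique | $\binom nk/n^{O(1)}$ |

By (1), every linear relaxation of the cut polytope that is at least as strong as the Goemans–Williamson relaxation also needs $2^n/n^{O(1)}$ inequalities. Bounds of this type of the form $2^{\Omega(n)}$ are due to Braun, Fiorini, Pokutta and Steurer [3].

Theorem 2 gives the explicit bound $2^{n/7}/(4n)^6$ for $\operatorname{COR}(n)$. It gives $\operatorname{xc}_{\rm psd}=2^{\Theta(k\log k)}$ for the quadratic assignment polytope. It also shows that semidefinite formulations have at most a polynomial advantage over linear ones on this whole class:
$$\operatorname{xc}(\operatorname{COR}(X))\le(4n)^{42}\operatorname{xc}_{\rm psd}(\operatorname{COR}(X))^7.$$

### The idea

The key step of [16] partitions the cube by a linear checksum, the Hamming syndrome. Polynomially many classes suffice to separate nearby points, so the partition does not affect the exponential rate. Sergeev builds large rectangles from the classes and then averages over a symmetric family of them.

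Our proofs also involve a checksum, but in the inequalities rather than the rectangles. For a random integer checksum $\langle a,x\rangle$, the valid inequality $(\langle a,x\rangle-t)^2\ge0$ is tight on exactly one class. Polynomially many classes again suffice, this time to decorrelate all distinct points, including nearby ones (Lemma 3). As a result, a sum over a class is close to a slowly varying function of the label $t$.

For linear formulations, this forces a rectangle to have an orthogonality structure that bounds its size. For semidefinite formulations, it produces a determinant of low degree with too many zeros.

Several supporting tools are standard. Lemma 3 is a second-moment estimate in the spirit of the leftover hash lemma [10]. Section 3 uses the corruption method of Razborov [14], in the form of Fiorini's hyperplane separation bound (see [15]). Bounding the size of a matrix inequality by the degree of its determinant is also classical (see [9]).

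The only external result used in the proofs is the following.

**Factorization theorem** ([17] for linear formulations, [7, 8] for semidefinite ones). *Let $P$ be a polytope of dimension at least one. Take finitely many points $p_x\in P$ and affine functions $\ell_z$ that are nonnegative on $P$, and put $M(z,x)=\ell_z(p_x)$.*

- *If $\operatorname{xc}(P)=r$, then $M$ is a sum of $r$ nonnegative matrices of rank at most one.*
- *If $\operatorname{xc}_{\rm psd}(P)=r$, then $M(z,x)=\operatorname{tr}(U_zV_x)$ for some real psd $r\times r$ matrices $U_z,V_x$.*

## 2. Checksum classes

Let $L>2n$ be an integer, to be chosen separately in the two proofs. Put
$$m=n+1,\qquad T=nL,\qquad Q=2T,\qquad D=2n^2,\qquad \omega=\frac DQ=\frac nL.$$
Then
$$\omega^4T^3=n^7/L.\tag{2}$$

Define
$$A=\{0,\dots,L-1\}^n,\qquad I=\{-1,\dots,T-2\},\qquad J=\{-2,\dots,T-1\},\qquad Z=A\times I.$$
Thus $|I|=T$ and $J=I+\{-1,0,1\}$. Expectations over $a\in A$ and $z\in Z$ are uniform.

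For $x\in\{0,1\}^n$ let $\hat x=(x,-1)\in\mathbb R^m$. If $Y=xx^{\mathsf T}$, then $\widehat Y=\hat x\hat x^{\mathsf T}$. For $z=(a,t)\in Z$ put
$$s_z(x)=\langle z,\hat x\rangle=\langle a,x\rangle-t.$$
Since $0\le\langle a,x\rangle\le T-1$, we have $|s_z(x)|\le T$. For each $a$ and $x$, exactly one $t\in I$ gives $s_z(x)=1$, and at most one gives $s_z(x)=0$.

Write $e(y)=e^{2\pi iy}$ and let
$$K(y)=\frac1Q\sum_{|j|\le D}e(jy/Q)\qquad(y\in\mathbb R).$$
This is a real trigonometric polynomial of period $Q$ and degree $D$. The first lemma lets us replace the indicator of a checksum class by $K$.

**Lemma 3.** *Let $g$ map $\{0,1\}^n$ to a real Euclidean space, and define*
$$\Delta_g(a,t)=\sum_xg(x)\Big(\mathbf 1[\langle a,x\rangle=t]-K(\langle a,x\rangle-t)\Big).$$
*Then*
$$\mathbb E_a\sum_{t\in J}\|\Delta_g(a,t)\|^2\le2\sum_x\|g(x)\|^2.$$

*Proof.* Let $H=\{j\in\mathbb Z:-T<j\le T,\ |j|>D\}$ and
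$$g_a(j)=\sum_xg(x)\,e(j\langle a,x\rangle/Q).$$
For $t\in J$ we have $|\langle a,x\rangle-t|\le T+1<Q$. So $\langle a,x\rangle=t$ holds exactly when it holds modulo $Q$. Expanding the indicator in characters modulo $Q$ gives
$$\Delta_g(a,t)=\frac1Q\sum_{j\in H}e(-jt/Q)\,g_a(j).$$
The elements of $J$ are distinct modulo $Q$, so Parseval's identity yields
$$\sum_{t\in J}\|\Delta_g(a,t)\|^2\le\frac1Q\sum_{j\in H}\|g_a(j)\|^2.\tag{3}$$

Fix $j\in H$ and put $\phi=\frac1L\sum_{b=0}^{L-1}e(jb/Q)$. Since $D<|j|\le Q/2$,
$$|\phi|\le\frac1{L|\sin(\pi j/Q)|}\le\frac Q{2L|j|}\le\frac1{2n}.$$
The coordinates of $a$ are independent. Hence the matrix with entries $\mathbb E_a\,e(j\langle a,x-y\rangle/Q)$, indexed by $x,y\in\{0,1\}^n$, equals
$$\begin{pmatrix}1&\bar\phi\\ \phi&1\end{pmatrix}^{\otimes n}.$$
Its operator norm is $(1+|\phi|)^n\le e^{1/2}<2$. Applying this to each coordinate of $g$ gives
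$$\mathbb E_a\|g_a(j)\|^2\le2\sum_x\|g(x)\|^2.$$
Now average (3) over $a$ and use $|H|\le Q$. ∎

The second lemma says that $K$ is locally very close to a quadratic.

**Lemma 4.** *For all real $y$ and $d$,*
$$\left|K(y+d)-\frac{d(d-1)}2K(y-1)-(1-d^2)K(y)-\frac{d(d+1)}2K(y+1)\right|\le84\,\omega^4|d^3-d|.$$

*Proof.* The three subtracted terms form the Lagrange interpolant of $d\mapsto K(y+d)$ at the nodes $-1,0,1$. The remainder is at most $|d^3-d|\sup|K'''|/6$ in absolute value. Termwise differentiation gives
$$\sup|K'''|\le\frac{2D}Q(2\pi\omega)^3=16\pi^3\omega^4<504\,\omega^4.\qquad∎$$

## 3. Linear formulations

In this section set
$$L=2^{15}m^{11},\qquad B=20m^3,\qquad \eta=\frac1{4T^3},\qquad \Gamma=2^{21}m^6T^5.$$
For $S\subseteq\{0,1\}^n$, write $S_k(z)=\{x\in S:s_z(x)=k\}$.

The main estimate compares two consecutive checksum classes of $S$. Its right side is polynomial in $n$, however large $S$ is.

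**Proposition 5.** *For $S\subseteq\{0,1\}^n$, let*
$$h(z)=|S_1(z)|-B\,|S_0(z)|-\eta|S|.$$
*Then $\mathbb E_z\max\{h(z),0\}\le\Gamma$.*

*Proof.* We may assume that $S$ is nonempty.

**Step 1: exceptional checksums.** Apply Lemma 3 to $g(x)=\mathbf 1_S(x)\,\hat x\hat x^{\mathsf T}$ with the Frobenius norm. Here $\|g(x)\|_F\le m$. Put
$$\varepsilon=\frac\eta{128m^2}=\frac1{2^9m^2T^3}.$$
Call $z=(a,t)\in Z$ *good* if $\|\Delta_g(a,t+k)\|_F\le\varepsilon|S|$ for all $k\in\{-1,0,1\}$.

For each such $k$, Lemma 3 gives $\mathbb E_z\|\Delta_g(a,t+k)\|_F^2\le2m^2|S|/T$. By Markov's inequality,
$$\Pr[z\text{ is not good}]\le\frac{6m^2}{T\varepsilon^2|S|}.$$
Since $h(z)\le|S|$, the points that are not good contribute at most
$$\frac{6m^2}{T\varepsilon^2}=6\cdot2^{18}m^6T^5\tag{4}$$
to $\mathbb E_z\max\{h(z),0\}$.

Now let $z$ be good, let $k\in\{-1,0,1\}$, and let $q(x)=\langle u,\hat x\rangle\langle v,\hat x\rangle$ with $u,v\in\mathbb R^m$. Then
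$$\Big|\sum_{x\in S_k(z)}q(x)-\sum_{x\in S}q(x)K(s_z(x)-k)\Big|
=|u^{\mathsf T}\Delta_g(a,t+k)v|\le\|u\|\,\|v\|\,\varepsilon|S|.\tag{5}$$

**Step 2: nearby good checksums.** The side lengths $L$ and $T$ of the box $Z$ are divisible by $4$. We can therefore partition $Z$ into translates of $\{0,2\}^m$, which we call *cells*.

Let $z,z'$ be good points of the same cell, and put $d(x)=\langle z'-z,\hat x\rangle$. We claim that
$$\big|\{x\in S_1(z):d(x)\ne0\}\big|\le|S_0(z')|+4m^2|S_0(z)|+\frac{\eta|S|}{4m}.\tag{6}$$

Each $d(x)$ is an even integer with $|d(x)|\le2m$. Apply Lemma 4 with $y=s_z(x)$ and $d=d(x)$, so that $y+d=s_{z'}(x)$, and sum over $x\in S$. By (2), the total interpolation error is at most
$$672\,m^3\omega^4|S|=\frac{2688\,m^3n^7}{L}\,\eta|S|\le\frac{\eta|S|}{8m}.$$

Next use (5) to replace each of the four sums involving $K$ by a sum over a class. As linear forms in $\hat x$, the functions $1$, $d$ and $d\pm1$ have coefficient vectors of norm at most $1$, $2\sqrt m$ and $3\sqrt m$, respectively. We apply (5) at $z'$ with $q=1$, and at $z$ with $q$ equal to $d(d-1)/2$, $1-d^2$ and $d(d+1)/2$. The total error is at most
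$$(1+3m+9m+3m)\,\varepsilon|S|\le\frac{\eta|S|}{8m}.$$
Consequently,
$$\sum_{x\in S_1(z)}\frac{d(d-1)}2+\sum_{x\in S_0(z)}(1-d^2)+\sum_{x\in S_{-1}(z)}\frac{d(d+1)}2\le|S_0(z')|+\frac{\eta|S|}{4m},$$
where $d=d(x)$ in each sum.

The third sum is nonnegative, and the second is at least $-4m^2|S_0(z)|$. In the first sum every term is nonnegative, and a term is at least $1$ when $d\ne0$, because $d$ is even. This proves (6).

**Step 3: counting within a cell.** Call $z$ *heavy* if it is good and $h(z)>0$. Fix a cell containing a heavy point. Among its heavy points choose $z$ with $\sigma=|S_1(z)|$ largest.

Every heavy $z'$ in this cell, including $z$ itself, satisfies $|S_0(z')|\le\sigma/B$. Also $\eta|S|\le\sigma$. So (6) gives
$$\big|\{x\in S_1(z):\langle z'-z,\hat x\rangle\ne0\}\big|\le\frac{5m^2\sigma}B+\frac\sigma{4m}=\frac\sigma{2m}.\tag{7}$$

Let $W$ be the span of the differences $z'-z$ over the heavy points $z'$ of the cell, and let $\rho=\dim W\le m$. Choose a basis of $W$ among these differences and apply (7) to each basis vector. It follows that at least $\sigma/2$ points $x\in S_1(z)$ satisfy $\hat x\in W^\perp$.

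An affine subspace of dimension $p$ contains at most $2^p$ points of a product of sets of size at most two, because its projection to some $p$ coordinates is injective (cf. [13]). Applying this to $z+W$ shows that the cell has at most $2^\rho$ heavy points. Applying it to $W^\perp$ gives $\sigma/2\le2^{m-\rho}$. Hence
$$\sum_{z'\text{ heavy in the cell}}h(z')\le2^\rho\sigma\le2\cdot2^m.$$

Each cell has $2^m$ points, so the good points contribute at most $2$ to $\mathbb E_z\max\{h(z),0\}$. Adding (4) gives a total of at most $\Gamma$. ∎

### Proof of Theorem 1

The upper bound was noted in the introduction. Let $P$ satisfy (1), as $\operatorname{COR}(X)$ itself does, and let $r=\operatorname{xc}(P)$.

Put $\gamma=1/(4B)$ and $\ell_z(Y)=z^{\mathsf T}\widehat Yz+\gamma$ for $z\in Z$. We have $\|z\|^2\le2T^2$, $T\le2^{15}m^{12}$ and $m\le2n$. Therefore
$$\|z\|^2/\gamma\le160\,m^3T^2\le2^{38}m^{27}\le(6n)^{27}.$$
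By (1), each $\ell_z$ is nonnegative on $P$. The factorization theorem shows that the matrix
$$M(z,x)=\ell_z(xx^{\mathsf T})=s_z(x)^2+\gamma\qquad(z\in Z,\ x\in X)$$
is a sum of $r$ nonnegative matrices of rank at most one. The entries of $M$, and hence those of each summand, lie in $[0,2T^2]$.

For a matrix $R$ indexed by $Z\times X$, define
$$\Lambda(R)=\mathbb E_z\sum_{x\in X}\Big(\mathbf 1[s_z(x)=1]-B\,\mathbf 1[s_z(x)=0]-\eta\Big)R(z,x).$$
For fixed $x$, the event $s_z(x)=1$ has probability $1/T$, and the event $s_z(x)=0$ has probability at most $1/T$. Thus
$$\Lambda(M)\ge|X|\Big(\frac1T-\frac{B\gamma}T-2\eta T^2\Big)=\frac{|X|}{4T}.\tag{8}$$

Each summand of $M$ can be written as $2T^2uv^{\mathsf T}$ with $u\in[0,1]^Z$ and $v\in[0,1]^X$. The function $\Lambda(uv^{\mathsf T})$ is bilinear, so its maximum on this domain is attained at indicator vectors $u=\mathbf 1_{Z'}$ and $v=\mathbf 1_S$. For these, Proposition 5 gives
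$$\Lambda(uv^{\mathsf T})=\mathbb E_z\big[\mathbf 1_{Z'}(z)h(z)\big]\le\Gamma.$$
Hence $\Lambda(M)\le2T^2\Gamma r$. Together with (8), this yields
$$|X|\le8T^3\Gamma r=2^{24}m^6T^8r\le2^{144}m^{102}r\le(6n)^{102}r.\qquad∎$$

## 4. Semidefinite formulations

We first normalize the factors, using a variant of the rescaling of Briët, Dadush and Pokutta [5].

**Lemma 6.** *If a finite nonzero matrix $M$ has a psd factorization of size $r$, then it has one of size at most $r$ with $\operatorname{tr}V_x\le r$ and $\operatorname{tr}U_z\le\max M$ for all $x,z$.*

*Proof.* Compress all factors to the span of the ranges of the $V_x$, and let $r'\le r$ be its dimension. The convex hull of the $V_x$ now contains a positive definite matrix. Let $\bar V$ maximize the determinant on this convex hull. Replacing $V_x$ by $\bar V^{-1/2}V_x\bar V^{-1/2}$ and $U_z$ by $\bar V^{1/2}U_z\bar V^{1/2}$, we may assume $\bar V=\mathrm{Id}$.

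The derivative of $\det((1-\lambda)\mathrm{Id}+\lambda V_x)$ at $\lambda=0$ is $\operatorname{tr}V_x-r'$. By maximality it is nonpositive. Finally, $\operatorname{tr}U_z=\operatorname{tr}(U_z\bar V)$ is a convex combination of entries of $M$. ∎

### Proof of Theorem 2

Let $N=|X|$ and $r=\operatorname{xc}_{\rm psd}(\operatorname{COR}(X))$. Use the notation of Section 2 with
$$L=2^{10}n^7r.$$
Suppose, for a contradiction, that
$$N\ge2^{24}r^2T^6/L.\tag{9}$$
In particular, $N\ge L$.

Consider the matrix
$$M(z,x)=s_z(x)\big(s_z(x)+1\big)\qquad(z\in Z,\ x\in X).$$
Each row is an affine function of $xx^{\mathsf T}$. The entries lie in $[0,2T^2]$, because $s_z(x)$ is an integer of absolute value at most $T$. The rows are therefore slacks of valid inequalities for $\operatorname{COR}(X)$, namely those of Boros and Hammer [2].

By the factorization theorem and Lemma 6, there are psd matrices of order at most $r$ with
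$$M(z,x)=\operatorname{tr}(U_zV_x),\qquad\|V_x\|_F\le\operatorname{tr}V_x\le r,\qquad\operatorname{tr}U_z\le2T^2.$$

**Step 1: choosing a checksum.** For $a\in A$, integer $t$ and real $\tau$, define
$$c(t)=|\{x\in X:\langle a,x\rangle=t\}|,$$
$$F(t)=\sum_{x\in X:\,\langle a,x\rangle=t}V_x,\qquad G(\tau)=\sum_{x\in X}V_x\,K(\langle a,x\rangle-\tau).$$
The matrices $V_x$ do not depend on $a$. Lemma 3, with $g(x)=V_x$ on $X$ and $g=0$ elsewhere, gives
$$\mathbb E_a\sum_{t\in J}\|F(t)-G(t)\|_F^2\le2Nr^2.$$
Two distinct points have the same checksum with probability at most $1/L$, so
$$\mathbb E_a\sum_tc(t)^2\le N+N^2/L\le2N^2/L.$$
By Markov's inequality, we can fix one $a$ for which both
$$\sum_{t\in J}\|F(t)-G(t)\|_F^2\le6Nr^2\qquad\text{and}\qquad\sum_tc(t)^2\le\frac{6N^2}L.\tag{10}$$

Put $\delta=N/(2^7T^3)$. Call $t\in I$ *useful* if

- (i) $c(t+1)\ge N/(2T)$, and
- (ii) $\|F(t+k)-G(t+k)\|_F<\delta$ for all $k\in\{-1,0,1\}$.

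We have $\sum_{t\in I}c(t+1)=N$, and the values of $t$ that fail (i) contribute at most $N/2$ to this sum. By Cauchy–Schwarz and (10), at least $(N/2)^2/(6N^2/L)=L/24$ values satisfy (i).

By (9) and (10), the number of values that fail (ii) is at most
$$\frac{18Nr^2}{\delta^2}=\frac{18\cdot2^{14}r^2T^6}N\le\frac{18L}{2^{10}}<\frac L{48}.$$
So at least $L/48$ values of $t$ are useful.

**Step 2: each useful value gives a zero.** Let $t$ be useful. Since $F(t)\succeq0$, condition (ii) gives
$$G(t)+\delta\,\mathrm{Id}\succ0.\tag{11}$$

Write $U=U_{(a,t)}$ and
$$f(\tau)=\operatorname{tr}(UG(\tau))=\sum_{x\in X}M((a,t),x)\,K(\langle a,x\rangle-\tau).$$
Apply Lemma 4 with $y=\langle a,x\rangle-t$ and $d=1/2$. The interpolation error is at most $32\omega^4$. Multiplying by $M((a,t),x)$ and summing over $x$ gives
$$f(t-\tfrac12)\le-\tfrac18f(t+1)+\tfrac34f(t)+\tfrac38f(t-1)+64NT^2\omega^4.$$
By (2), the last term equals $64(n^7/L)(N/T)$, which is at most $N/(16T)$.

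The definition of $M$ and condition (i) give
$$\operatorname{tr}(UF(t))=\operatorname{tr}(UF(t-1))=0,\qquad\operatorname{tr}(UF(t+1))=2c(t+1)\ge N/T.$$
By (ii), each $f(t+k)$ differs from $\operatorname{tr}(UF(t+k))$ by at most $\delta\operatorname{tr}U$, and $\delta\operatorname{tr}U\le N/(64T)$. The absolute values of the three interpolation coefficients sum to $5/4$. Therefore
$$\operatorname{tr}\Big(U\big(G(t-\tfrac12)+\delta\,\mathrm{Id}\big)\Big)\le\frac NT\Big(-\frac18+\frac54\cdot\frac1{64}+\frac1{16}+\frac1{64}\Big)<0.$$

Since $U\succeq0$, the matrix $G(t-\frac12)+\delta\,\mathrm{Id}$ has a negative eigenvalue. By (11) and continuity of the least eigenvalue, the function
$$p(\tau)=\det\big(G(\tau)+\delta\,\mathrm{Id}\big)$$
has a zero in $(t-\frac12,t)$.

**Step 3: counting zeros.** The entries of $G$ are trigonometric polynomials of period $Q$ and degree at most $D$. Hence $p$ is a trigonometric polynomial of degree at most $rD$. It is nonzero by (11), so it has at most $2rD=4n^2r$ zeros in a period.

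The intervals $(t-\frac12,t)$ for $t\in I$ are disjoint and lie within one period. Thus $L/48\le4n^2r$, which contradicts $L=2^{10}n^7r$.

So (9) is false, and
$$N<2^{24}r^2n^6L^5=2^{74}n^{41}r^7\le(4n)^{42}r^7.\qquad∎$$

## 5. Remaining questions

I have not optimized the polynomial factors. Theorem 1 does not decide whether $\operatorname{xc}(\operatorname{COR}(n))$ is exactly $2^n$, or even $\Theta(2^n)$. For semidefinite formulations, Theorem 2 places the base of the exponential between $2^{1/7}$ and $2$ but does not determine it.
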